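\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cell}{\mathtt{cell}}
\newcommand{\node}{\mathtt{node}}
\newcommand{\lcp}{\mathtt{lcp}}
\newcommand{\search}{\mathtt{search}}
\newcommand{\fetch}{\mathtt{fetch}}

\begin{document}
\title{Optimal Orthogonal Point Location in Every Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study point location among $n$ disjoint axis-parallel boxes in $d$ dimensions. In higher dimensions, doubly logarithmic query time with near-linear space was known only in special cases, such as fat boxes. For general boxes the known query times grow by a nearly logarithmic factor with each dimension. We show that this growth is unnecessary.

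For every fixed $d$ we describe a word RAM data structure that uses $O(n)$ words and answers a query in $O(\log\log U)$ expected time, where $U$ is the size of the universe. Its answers are always correct. With $O(n\log^{\eps}n)$ words the same query time holds in the worst case. This query time is optimal, and it is new for all $d\ge 3$. For real coordinates we obtain $O(n)$ space and $O(\log n)$ worst-case query time, which was known only for $d\le 3$. All bounds extend to rectangle stabbing when every point is covered by a bounded number of boxes.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In the rectangle stabbing problem we store $n$ axis-parallel boxes in $d$ dimensions, and a query asks for the boxes that contain a given point $q$. The \emph{ply} of a set of boxes is the largest number of boxes with a common point. The case of disjoint boxes, that is, of ply one, is the \emph{orthogonal point location} problem. Disjoint boxes that fill the whole space form a \emph{subdivision}. Unless stated otherwise, coordinates belong to $[U]=\{0,\ldots,U-1\}$, the model is the word RAM with $w\ge\log(nU)$ bits per word, $d$ is a constant, and $\eps>0$ is an arbitrarily small constant.

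The classical question about point location is whether linear space and $O(\log n)$ query time can be achieved together. On the word RAM the corresponding goal is $O(\log\log U)$, the cost of one predecessor search. In the plane this goal was reached by Chan~\cite{Chan13}. Much less is known in higher dimensions. Edelsbrunner, Haring, and Hilbert~\cite{EHH86} obtained linear space and $O(\log^{d-1}n)$ query time in 1986. After further work~\cite{AAL10,Rahul15}, Chan, Nekrich, Rahul, and Tsakalidis~\cite{CNRT18} achieved $O(\log_w n)$ time for $d=3$, leaving open whether this is optimal, and $O(\log_w^2n)$ time for $d=4$. Their method reduces point location to general rectangle stabbing in dimension $d-1$, so it becomes slower with every further dimension. For three-dimensional subdivisions, $O((\log\log U)^2)$ time is known~\cite{BKS95,Chan13,CNRT18}. In arbitrary dimension, $O(\log\log U)$ time has required additional structure: either the boxes come from a binary space partition~\cite{Chan13}, or they are \emph{fat}, meaning that they have bounded aspect ratio~\cite{IL00}.

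In this paper we show that no such assumption is needed. For any set of boxes of constant ply, in any fixed dimension, stabbing queries can be answered in $O(\log\log U)$ expected time with $O(n)$ words of space. The same structure never spends more than $O(\log\log U+\log^{\eps}n)$ time on a query. With $O(n\log^{\eps}n)$ words, the query time is $O(\log\log U)$ in the worst case. See Table~\ref{tab:results}. For real coordinates we obtain linear space and $O(\log n)$ worst-case query time in every fixed dimension. The last result extends to convex polytopes with a bounded number of facet orientations.

\begin{table}[tbh]
\centering
\begin{tabular}{|l|c|c|c|c|}\hline
Reference & $d$ & Space & Time & Boxes\\ \hline
\cite{Chan13} & 2 & $O(n)$ & $O(\log\log U)$ & Disjoint\\
\cite{CNRT18} & 3 & $O(n)$ & $O((\log\log U)^2)$ & Subdivision\\
\cite{CNRT18} & 3 & $O(n)$ & $O(\log_w n)$ & Disjoint\\
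\cite{CNRT18} & 4 & $O(n)$ & $O(\log_w^2 n)$ & Disjoint\\
\cite{EHH86} & $\ge 2$ & $O(n)$ & $O(\log^{d-1}n)$ & Disjoint\\
\cite{IL00} & any & $O(n\log\log U)$ & $O(\log\log U)$ & Disjoint and fat\\
{\bf New} & any & $O(n\log^{\eps}n)$ & $O(\log\log U)$ & Constant ply\\
{\bf New} & any & $O(n)$ & $O(\log\log U)$ expected & Constant ply\\
{\bf New} & any & $O(n)$ & $O(\log\log U+\log^{\eps}n)$ & Constant ply\\ \hline
\end{tabular}
\caption{Data structures for orthogonal point location. Space is measured in words.}
\label{tab:results}
\end{table}

Our query algorithm searches for the \emph{shape} of the answer. This is a vector of $d$ prefix lengths, defined in Section~\ref{sec:cells}, and it has only $O(\log^d n)$ possible values. Suppose that the boxes are disjoint, and take three groups of candidate shapes such that the second lies between the other two in every coordinate. Consider the dyadic cell around $q$ whose shape is the coordinate-wise minimum of the second group. If this cell contains no box corner, then the second group is ruled out. Otherwise we can afford to store information about the cell. One bit suffices, because the first and the third group cannot both occur in the cell: the two boxes would cross. In either case one table look-up removes a group.

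Section~\ref{sec:game} shows how to choose groups that hold a constant fraction of the candidates, and how to deal with candidates that tie in some coordinate. Section~\ref{sec:main} describes the data structure. In Section~\ref{sec:linear} we reduce its space to linear, using a compressed representation of small sets of boxes given in Appendix~\ref{sec:small}.

\myparagraph{Related Work.}
Our starting point is the work of Chan, Nekrich, and Smid~\cite{CNS19} on the benefits of fatness for orthogonal problems. Among other results, they report the $k$ fat three-dimensional boxes stabbed by a point in $O(\log U\log\log U+k)$ time and linear space, with no bound on the ply. Our results show that bounded ply alone gives doubly logarithmic time. Fatness alone does not; see the remarks in Section~\ref{sec:linear}.

Binary search on prefix lengths goes back to van Emde Boas trees and Willard's tries~\cite{Willard83}. Searching over vectors of prefix lengths is known in packet classification as tuple space search~\cite{SSV99}. For conflict-free filters in two dimensions it gives $O((\log\log U)^2)$ time~\cite{WSV01}. Earlier point location structures~\cite{EHH86,BKS95,Chan13,CNRT18} use two facts that we also rely on: disjoint boxes cannot cross, and boxes that meet a common hyperplane form a problem of lower dimension. Our contribution is a way of choosing the cells so that each non-crossing test makes constant-factor progress in any dimension.

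\section{Cells and Shapes}
\label{sec:cells}
The input is a set of $n$ closed boxes of ply at most $\Delta$. Hidden constants may depend on $d$, $\Delta$, and $\eps$. We assume that $\eps\le 1/2$ and that $n$ exceeds a sufficiently large constant. Logarithms are binary. All dictionaries are static hash tables with linear space and constant worst-case look-up time~\cite{FKS84}.

\myparagraph{Rank Space.}
On each axis we sort the $2n$ endpoints, putting lower endpoints before upper endpoints of the same value. We replace the $j$-th endpoint by $2j$ and make the boxes open. A query coordinate $x$ is replaced by $2\rho+1$, where $\rho$ counts the lower endpoints that are at most $x$ and the upper endpoints that are less than $x$. This preserves the answer to every query. It also preserves which pairs of boxes intersect. Since pairwise intersecting boxes have a common point, the ply is still at most $\Delta$. Translating a query takes $O(\log\log U)$ worst-case time with $O(n)$ words~\cite{Willard83}. From now on a box is a product of open intervals $b_i=(b_i^-,b_i^+)$.

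Let $r$ be an integer constant, fixed in Section~\ref{sec:main}. Let $m$ be the least integer with $m^r\ge\log(4n+2)$, and put $L=m^r$. We view coordinates as strings of $L=\Theta(\log n)$ bits. Since $n\le\Delta U^d$, we have $\log m=O(\log\log U)$.

\myparagraph{Cells and Incidences.}
Let $\lcp(x,y)$ be the length of the longest common prefix of $x$ and $y$. The \emph{node} $\node(x,s)$ of \emph{depth} $s$ is the set of integers in $[2^L]$ that share their first $s$ bits with $x$. Two nodes are either nested or disjoint. For $p\in[2^L]^d$ and a vector of depths $\sigma$, the set
\[ \cell(p,\sigma)=\node(p_1,\sigma_1)\times\cdots\times\node(p_d,\sigma_d) \]
is a \emph{cell} of \emph{shape} $\sigma$. A cell is described by $O(1)$ words.

An \emph{incidence} is a pair $(p,b)$, where $b$ is an input box and $p\in[2^L]^d$ lies in $b$. We define
\[ a_i(b)=\lcp(b_i^-,b_i^+),\qquad
   \tau_i(p,b)=\max\{\lcp(p_i,b_i^-),\,\lcp(p_i,b_i^+)\}. \]
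The vector $\tau(p,b)$ is the \emph{shape} of the incidence.

\begin{lemma}
\label{lemma:basic}
Let $(p,b)$ be an incidence, and write $a_i=a_i(b)$ and $\tau_i=\tau_i(p,b)$.
\begin{enumerate}
\item[(i)] $a_i<\tau_i<L$.
\item[(ii)] $\node(p_i,s)$ contains both endpoints of $b_i$ if $s\le a_i$, and exactly one if $a_i<s\le\tau_i$. It is contained in $b_i$ if $s>\tau_i$.
\item[(iii)] If $(p',b)$ is an incidence with $p'_i\in\node(p_i,\tau_i+1)$, then $\tau_i(p',b)=\tau_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number $p_i$ lies strictly between the two endpoints, so it shares their first $a_i$ bits and equals neither of them. The endpoints differ in the next bit, and $p_i$ agrees there with exactly one of them. This gives (i) and the first part of (ii). A node that contains $p_i$ and neither endpoint lies inside $b_i$. In (iii), $p_i$ differs from each endpoint within the first $\tau_i+1$ bits, and these bits are the same in $p'_i$.
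\end{proof}

\myparagraph{Registered Boxes.}
We build an $m$-ary hierarchy on the depths. The interval $[L]$ is a \emph{block}. Every block of length greater than one is cut into $m$ blocks of equal length. These are its \emph{children}, numbered $0,\ldots,m-1$ in increasing order. For $a\in[L]$ let
\[ Z(a)=\{\min J : J \text{ is a child of a block that contains } a\}. \]
Then $|Z(a)|\le rm$. A box $b$ is \emph{registered} at a cell $c$ of shape $\sigma$ if $c$ contains a corner of $b$ and $\sigma_i\in Z(a_i(b))$ for all $i$. Let $P(c)$ be the set of boxes registered at $c$. Each box is registered at no more than $(2rm)^d$ cells, so
\begin{equation}
\label{eq:reg}
\sum_c|P(c)|=O(nm^d).
\end{equation}

\section{A Search Game on a Grid}
\label{sec:game}
This section is purely combinatorial. Fix $1\le t\le d$ and let $\kappa=2\Delta+1$. A \emph{hyperplane} of the grid $[m]^t$ is a set $\{g: g_i=v\}$. A \emph{chain} is a sequence $G_1,\ldots,G_\kappa$ of nonempty subsets of $[m]^t$, called \emph{groups}, for which every axis is either increasing or decreasing. Axis $i$ is \emph{increasing} if $g_i<g'_i$ whenever $g\in G_j$, $g'\in G_{j'}$, and $j<j'$. It is \emph{decreasing} if $g_i>g'_i$ in all these cases.

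The first lemma is a positive-fraction form of the Erd\H{o}s--Szekeres theorem, in the spirit of~\cite{BV98}.

\begin{lemma}
\label{lemma:chain}
There is a constant $\delta>0$, depending only on $d$ and $\Delta$, with the following property. For any non-negative weights on $[m]^t$ with total $W>0$, there is either a hyperplane of weight at least $\delta W$, or a chain in which every group has weight at least $\delta W$.
\end{lemma}
\begin{proof}
Let $M=\kappa^{2^{d-1}}$, $\beta=1/(4dM)$, and $\delta=\frac12(1+1/\beta)^{-d}<\beta$. Suppose that every hyperplane has weight less than $\delta W$. We sweep each axis and close a slab as soon as its weight reaches $\beta W$. This gives at most $1+1/\beta$ slabs per axis, each of weight less than $2\beta W$. Together the slabs cut the grid into at most $(1+1/\beta)^d$ parts. Call a part \emph{rich} if its weight is at least $\delta W$. The rich parts have total weight at least $W/2$.

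We greedily choose rich parts, no two of which lie in a common slab. As long as fewer than $M$ parts are chosen, their slabs have total weight less than $Md\cdot2\beta W=W/2$, so another rich part is available. Thus we obtain $M$ parts that are strictly ordered along every axis. Sort them along the first axis. Every sequence of $x^2$ distinct numbers has a monotone subsequence of length $x$~\cite{ES35}. Applying this fact to each of the other $t-1$ axes leaves at least $\kappa$ parts, and any $\kappa$ of them form a chain.
\end{proof}

Consider the following game. In each round we present a chain, and an opponent \emph{discards} one of its groups. At the end we must name hyperplanes that cover all vectors that were never discarded. We could simply name every heavy hyperplane given by Lemma~\ref{lemma:chain}, but there may be $\Theta(\log m)$ of them. Iterative reweighting, as in~\cite{Clarkson95}, reduces this number to a constant.

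\begin{lemma}
\label{lemma:game}
There are integers $C$ and $\gamma$, depending only on $d$ and $\Delta$, and a strategy that plays $O(\log m)$ rounds and names at most $C$ hyperplanes. The decision tree of the strategy has at most $m^\gamma$ vertices.
\end{lemma}
\begin{proof}
Give each vector weight one and perform $T=\lceil(2/\delta)(d+1)\ln m\rceil$ steps. Let $W$ be the total weight before a step. If some hyperplane has weight at least $\delta W$, we \emph{select} one such hyperplane and halve the weights of its vectors. Otherwise we present the chain of Lemma~\ref{lemma:chain} and set the weights in the discarded group to zero. The total weight stays positive and drops by at least $\delta W/2$. After $T$ steps it is at most $m^de^{-\delta T/2}\le1/m$.

Hence a vector that was never discarded has been halved at least $\log m$ times. It lies on at most $d$ hyperplanes, so one of them was selected at least $(\log m)/d$ times. We name all hyperplanes that were selected this often. There are at most $dT/\log m$ of them, and the tree has at most $\kappa^{T+1}$ vertices. Since $m\ge2$, the ratio $T/\log m$ is bounded in terms of $d$ and $\Delta$.
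\end{proof}

\section{Rectangle Stabbing for Boxes of Bounded Ply}
\label{sec:main}
A query plays the game of Section~\ref{sec:game} a constant number of times, with the data structure acting as the opponent. The vectors of the game are base-$m$ digits of the unknown shapes $\tau(q,b)$.

\myparagraph{States.}
In a \emph{state} $S$ every axis is either \emph{active} or \emph{frozen}. An active axis $i$ carries a block $I_i$ of length at least $m$. A frozen axis $i$ carries a depth $s_i\in[L]$ and a side, left or right. For a frozen axis, let $z_i(p)$ be the smallest element of $\node(p_i,s_i)$ if the side is left, and the largest element if the side is right. An incidence $(p,b)$ \emph{belongs} to $S$ if
\begin{itemize}
\item $a_i(b)\in I_i$ and $\tau_i(p,b)\in I_i$ for every active axis $i$, and
\item $s_i\in Z(a_i(b))$, $s_i\le\tau_i(p,b)$, and $z_i(p)\in b_i$ for every frozen axis $i$.
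\end{itemize}
In the \emph{initial state} all axes are active with $I_i=[L]$. Every incidence belongs to it.

Let $(p,b)$ belong to a state $S$ with $t\ge1$ active axes. Its \emph{digit vector} $g\in[m]^t$ is indexed by the active axes, and $g_i$ is the number of the child of $I_i$ that contains $\tau_i(p,b)$. Its \emph{piece} is the product of $d$ factors: $\node(p_i,\tau_i(p,b)+1)$ for each active axis and $\{z_i(p)\}$ for each frozen axis. By Lemma~\ref{lemma:basic}(ii), the piece is contained in $b$.

\myparagraph{Testing a Chain.}
Fix such a state $S$ and a chain $G_1,\ldots,G_\kappa$ in $[m]^t$. An incidence has \emph{index} $j$ if it belongs to $S$ and its digit vector lies in $G_j$. For each $j$ we define a shape $\sigma^j$. On a frozen axis, $\sigma^j_i=s_i$. On an active axis, $\sigma_i^j$ is the smallest element of the child of $I_i$ with number $\min\{g_i:g\in G_j\}$.

\begin{lemma}
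\label{lemma:middle}
If $(p,b)$ has index $j$, then $b$ is registered at $\cell(p,\sigma^j)$.
\end{lemma}
\begin{proof}
On every axis $\sigma^j_i\le\tau_i(p,b)$, so the cell contains a corner of $b$ by Lemma~\ref{lemma:basic}(ii). On an active axis $\sigma_i^j\in Z(a_i(b))$ because $a_i(b)\in I_i$. On a frozen axis this holds by definition.
\end{proof}

Next we split the incidences into $\Delta$ classes that behave like disjoint boxes, as in Mirsky's decomposition of a partial order into antichains~\cite{Mirsky71}. For incidences $e$ and $e'$ that have indices, write $e\prec e'$ if $e$ has the smaller index and their pieces intersect. The \emph{height} of $e$ is the largest $h$ for which there is a sequence $e_1\prec\cdots\prec e_h=e$. If $e\prec e'$, then $e'$ has greater height than $e$.

\begin{lemma}
\label{lemma:height}
Every height is at most $\Delta$.
\end{lemma}
\begin{proof}
Let $e_1\prec\cdots\prec e_h$, and consider the factors of their pieces on one axis. Consecutive factors intersect. On a frozen axis they are therefore all equal. On an active axis they are nodes of strictly monotone depths, so they form a nested sequence. Hence the $h$ pieces have a common point, which lies in the boxes of all $h$ incidences.

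These boxes are distinct. Indeed, on an active axis any two of the incidences have nested factors and different values of $\tau_i$. By Lemma~\ref{lemma:basic}(iii) they cannot have the same box. Thus $h\le\Delta$.
\end{proof}

\begin{lemma}
\label{lemma:cross}
Let $c$ be a cell of shape $\sigma^j$ and let $p,p'\in c$. If $(p,b)$ has index less than $j$ and $(p',b')$ has index greater than $j$, then these incidences have different heights.
\end{lemma}
\begin{proof}
It suffices to show that their pieces intersect, and we check this on each axis. On an increasing axis, $\tau_i(p,b)+1\le\sigma_i^j$. So the factor of $(p,b)$ contains $\node(p_i,\sigma^j_i)$, and in particular it contains $p'_i$. The factor of $(p',b')$ also contains $p'_i$. On a decreasing axis, $\tau_i(p',b')+1\le\sigma^j_i$, and both factors contain $p_i$ for the same reason. On a frozen axis $\node(p_i,s_i)=\node(p'_i,s_i)$, so $z_i(p)=z_i(p')$.
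\end{proof}

\myparagraph{Data Structure.}
Let $K\ge0$ be a parameter. A cell $c$ is \emph{heavy} if $|P(c)|>K$. To \emph{scan} a cell $c\ni q$ that is not heavy means to report all boxes of $P(c)$ that contain $q$. A scan may also report other boxes that contain $q$. In this section we will take $K=0$, so that scans have nothing to do. A larger $K$ is used in Section~\ref{sec:linear}. We store the following.
\begin{enumerate}
\item[A.] The decision trees of Lemma~\ref{lemma:game} for $t=1,\ldots,d$. With each presented group we keep its coordinate-wise minimum.
\item[B.] A dictionary of the heavy cells. For each of the at most $2^d$ corner points of a heavy cell we keep the at most $\Delta$ boxes that contain this point.
\item[C.] A table of bits for each heavy cell $c$. Consider a state $S$ with $t\ge1$ active axes, a vertex of the tree for $t$ at which a chain is presented, and an index $j$ such that $\sigma^j$ is the shape of $c$. For each $1\le h\le\Delta$ we store one bit. It is $1$ if some incidence $(p,b)$ with $p\in c$ has index less than $j$ and height $h$, and it is $0$ otherwise.
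\end{enumerate}

\myparagraph{Query Algorithm.}
To answer a query $q$ we call $\search(S)$ on the initial state. At most $\Delta$ distinct boxes are ever reported, so duplicates can be suppressed in constant time. The procedure $\search(S)$ works as follows.
\begin{enumerate}
\item If all axes are frozen, let $c=\cell(q,(s_1,\ldots,s_d))$. If $c$ is heavy, test the boxes stored for its corner $(z_1(q),\ldots,z_d(q))$ and report those that contain $q$. If $c$ is not heavy, scan it. Return.
\item Otherwise play the strategy of Lemma~\ref{lemma:game} on the active axes. When it presents a chain, write down all pairs $(j,h)$ with $1\le j\le\kappa$ and $1\le h\le\Delta$. For each $j$, look up $c_j=\cell(q,\sigma^j)$.
\begin{enumerate}
\item If $c_j$ is not heavy, scan it and cross out $(j,h)$ for all $h$.
\item If $c_j$ is heavy, read its bit for $S$, the current vertex, $j$, and each $h$. If the bit is $0$, cross out $(j',h)$ for all $j'<j$. If it is $1$, cross out $(j',h)$ for all $j'>j$.
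\end{enumerate}
Then discard a group $G_j$ for which all pairs $(j,h)$ are crossed out.
\item For each hyperplane $\{g_i=v\}$ named by the strategy, let $J$ be child $v$ of $I_i$. Call $\search$ on the following states, which differ from $S$ only on axis $i$: the two states in which $i$ is frozen at depth $\min J$, and, if $|J|>1$, the state in which $i$ is active with block $J$.
\end{enumerate}

\begin{lemma}
\label{lemma:correct}
Step 2 always finds a group to discard. The call $\search(S)$ reports every box $b$ such that $(q,b)$ is an incidence that belongs to $S$.
\end{lemma}
\begin{proof}
Suppose that three pairs $(j_1,h)$, $(j_2,h)$, $(j_3,h)$ with $j_1<j_2<j_3$ remain at the end of a round. The cell $c_{j_2}$ must be heavy, since otherwise the second pair is crossed out. But then its bit crosses out the first or the third pair. So at most two pairs remain for each $h$, and at most $2\Delta<\kappa$ pairs remain in total. This proves the first claim.

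We prove the second claim by induction on the recursion. In step 1 the box $b$ contains $(z_1(q),\ldots,z_d(q))$ and is registered at $c$, so it is reported in both cases.

Now suppose that the digit vector of $(q,b)$ is discarded in some round of step 2. Let $j$ and $h$ be the index and the height of $(q,b)$ in that round. The pair $(j,h)$ was crossed out. This was not caused by a bit $0$, since $q$ lies in all tested cells and $(q,b)$ itself would make that bit equal to $1$. By Lemma~\ref{lemma:cross} it was not caused by a bit $1$. Hence $c_j$ was scanned, and $b$ was reported by Lemma~\ref{lemma:middle}.

If the digit vector is never discarded, it lies on a named hyperplane. Thus $\tau_i(q,b)\in J$ for some $i$ and $J$ considered in step 3. We show that $(q,b)$ belongs to one of the corresponding new states. Recall that $a_i(b)<\tau_i(q,b)$. If $a_i(b)\in J$, then $|J|>1$ and the incidence belongs to the state with block $J$. Otherwise $a_i(b)<s\le\tau_i(q,b)$ for $s=\min J$, and $s\in Z(a_i(b))$ because $a_i(b)\in I_i$. By Lemma~\ref{lemma:basic}(ii), $\node(q_i,s)$ contains exactly one endpoint of $b_i$. If this endpoint is $b_i^-$, then the largest element of the node lies in $[q_i,b_i^+)\subseteq b_i$. If it is $b_i^+$, then the smallest element lies in $(b_i^-,q_i]\subseteq b_i$. So the incidence belongs to one of the two frozen states.
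\end{proof}

\myparagraph{Analysis of Query Time.}
A call makes at most $3C$ recursive calls. Each of them either shortens a block by a factor of $m$ or freezes an axis, so the recursion has depth at most $dr$. There are therefore $O((3C)^{dr})=O(1)$ calls. A call plays $O(\log m)$ rounds, and a round takes constant time apart from its scans. After the reduction to rank space, a query takes $O(\log m)$ time plus $O(\log m)$ scans.

\myparagraph{Analysis of Space.}
Let $c$ be a heavy cell of shape $\sigma$. In a state that occurs in item~C for $c$, axis $i$ is either frozen at depth $\sigma_i$ or active with one of the $r$ blocks of length at least $m$ that contain $\sigma_i$. So there are at most $(r+2)^d=O(1)$ such states, and they can be addressed by their sides and block lengths. The table of $c$ thus has $O(m^\gamma)$ entries. By~(\ref{eq:reg}) there are $O(nm^d/(K+1))$ heavy cells. The decision trees have size $m^{O(1)}=o(n)$. Excluding the support for scans, the number of words is
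\begin{equation}
\label{eq:space}
O\!\left(n+\frac{nm^{\gamma+d}}{K+1}\right).
\end{equation}
The constant $\gamma$ does not depend on $r$, so we may now fix $r=\lceil(\gamma+2d+1)/\eps\rceil$. Since $\log L=O(m)$, this gives
\begin{equation}
\label{eq:choice}
m^{\gamma+2d}\log L=O(L^{\eps}).
\end{equation}

\myparagraph{Preprocessing.}
The cells $\cell(p,\tau(p,b)+(1,\ldots,1))$ partition the grid points of a box $b$ into at most $(2L)^d$ classes. Incidences in one class belong to the same states and have the same pieces and digit vectors, so we can work with the classes. There are $\log^{O(1)}n$ pairs of a state and a tree vertex. For each pair we compute the heights in order of increasing index, by asking for the largest height of an earlier piece that meets a given piece. Each bit of item~C is then an intersection test between a cell and a set of classes. These queries, and those needed for item~B, are orthogonal range queries in dimension at most $2d$, and range trees answer them in polylogarithmic time. The construction takes $n\log^{O(1)}n$ expected time, with randomness used only for hashing.

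Taking $K=0$, we obtain our first result.

\begin{theorem}
\label{theor:worst}
Fix $d$, $\Delta$, and $\eps>0$. Any $n$ axis-parallel boxes in $[U]^d$ of ply at most $\Delta$ can be stored in $O(n\log^{\eps}n)$ words so that the boxes containing a query point are reported in $O(\log\log U)$ worst-case time.
\end{theorem}

\section{Point Location in Linear Space}
\label{sec:linear}
We now take $K=m^{\gamma+d}$, which makes~(\ref{eq:space}) linear. It remains to support scans. We cannot keep the sets $P(c)$ as lists of pointers, because a box may be registered at $\Theta(m^d)$ cells. However, a box that contains $q$ can be identified from $q$ and only $O(\log L)$ further bits. This leads to the following lemma, proved in Appendix~\ref{sec:small}.

\begin{lemma}
\label{lemma:small}
For $K=m^{\gamma+d}$, scans can be supported with $O(n)$ words after $n\log^{O(1)}n$ expected preprocessing time. A scan is always correct and takes $O(K)$ time in the worst case. For every fixed query point and cell it takes $O(1)$ expected time.
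\end{lemma}

The sequence of cells scanned by a query is determined by the input and $q$, and does not depend on any random choice. So the $O(\log m)$ scans take $O(\log m)$ expected time. By~(\ref{eq:choice}), they take $O(K\log m)=O(\log^{\eps}n)$ time in the worst case. This proves our main result.

\begin{theorem}
\label{theor:linear}
Fix $d$, $\Delta$, and $\eps>0$. Any $n$ axis-parallel boxes in $[U]^d$ of ply at most $\Delta$ can be stored in $O(n)$ words so that the boxes containing a query point are always reported correctly. Every fixed query takes $O(\log\log U)$ time in expectation over the preprocessing, and $O(\log\log U+\log^{\eps}n)$ time in the worst case. The expected preprocessing time is $n\log^{O(1)}n$.
\end{theorem}

The original coordinates are used only in the reduction to rank space, which can also be done by binary search. All other operations act on integers of $O(\log n)$ bits.

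\begin{corollary}
\label{cor:real}
For fixed $d$, point location among $n$ disjoint axis-parallel boxes in $\mathbb{R}^d$ can be performed on a RAM with $O(n)$ space and $O(\log n)$ worst-case query time, using only comparisons on the coordinates. The same holds for stabbing queries on boxes of constant ply.
\end{corollary}

Since extra dimensions now cost only a constant factor, we can also handle some non-orthogonal inputs by lifting them.

\begin{corollary}
\label{cor:polytopes}
Fix $d\ge2$ and a finite set $F$ of nonzero vectors in $\mathbb{R}^d$. Consider $n$ full-dimensional convex polytopes with disjoint interiors, each facet of which is orthogonal to a vector of $F$. On a real RAM, the polytopes containing a query point can be reported with $O(n)$ space and $O(\log n)$ worst-case query time.
\end{corollary}
\begin{proof}
Every edge of such a polytope is orthogonal to $d-1$ independent vectors of $F$, so its direction lies in a fixed finite set. Let $u_1,\ldots,u_D$ consist of the vectors of $F$ and one normal of each hyperplane spanned by these edge directions. Map a point $x$ to $(u_1\cdot x,\ldots,u_D\cdot x)$, and map a polytope to the bounding box of its image. A point lies in a polytope exactly when its image lies in the corresponding box.

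For two input polytopes $A$ and $B$, the origin is not interior to the Minkowski difference $A-B$. So some facet of $A-B$ has an outer normal $u$ with $\max_{x\in A}u\cdot x\le\min_{x\in B}u\cdot x$. Every edge of $A-B$ is parallel to an edge of $A$ or of $B$, so $u$ is parallel to some $u_i$. Hence the boxes have disjoint interiors. They are full-dimensional, so their ply is at most $2^D$, and Corollary~\ref{cor:real} applies.
\end{proof}

\myparagraph{Remarks.}
The query time $O(\log\log U)$ is optimal as a function of $U$. Point location among intervals already solves predecessor search. For $U=n^2$ and $w=\Theta(\log n)$, predecessor search with $n\log^{O(1)}n$ words requires $\Omega(\log\log U)$ time, even with randomization~\cite{PT06,PT07}.

The bound on the ply cannot be dropped. With $n\log^{O(1)}n$ words of $\Theta(\log n)$ bits, deciding whether a point stabs any of $n$ planar rectangles requires $\Omega(\log n/\log\log n)$ time~\cite{Patrascu11}. Nor can it be replaced by fatness when $d\ge3$, as a stretching argument like the one in~\cite{CNS19} shows. Given a rectangle $[x_1,x_2]\times[y_1,y_2]$ in $[U]^2$, let $s=U(y_2-y_1+1)-1$. A point $(x,y)\in[U]^2$ lies in the rectangle exactly when $(x,-x,Uy)$ lies in the cube
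\[ [x_1,x_1+s]\times[-x_2,-x_2+s]\times[Uy_1,Uy_1+s]. \]
Thus the same lower bound holds for stabbing three-dimensional cubes.

Our hidden constants grow very quickly with $d$. We also leave open whether linear space can be combined with $O(\log\log U)$ \emph{worst-case} time for $d\ge3$, and whether Corollary~\ref{cor:real} holds on a pointer machine for $d\ge4$.

\appendix

\section{Stabbing Queries on a Small Set of Boxes}
\label{sec:small}
Here we prove Lemma~\ref{lemma:small}. We combine the blind trie search of~\cite{AFK84,FW93} with prefix fingerprints, as used in~\cite{BBPV09}, and add a check that detects every harmful fingerprint collision. A cell $c$ is \emph{light} if $1\le|P(c)|\le K$. We assume that light cells exist, since otherwise scans have nothing to do.

\myparagraph{Names of Boxes.}
The \emph{enclosing cell} $E(b)$ is the cell of shape $a(b)=(a_1(b),\ldots,a_d(b))$ that contains the corners of $b$. On each axis the two endpoints of $b$ lie in different halves of $E(b)$, so $b$ contains the center of $E(b)$ as a real point. Therefore at most $\Delta$ boxes have the same enclosing cell, and we number them starting from one. The \emph{name} of $b$ consists of $a(b)$ and this number. It has $O(\log L)$ bits.

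We keep all boxes in a dictionary indexed by enclosing cell and number. For a name $\nu=(a,j)$, the operation $\fetch(q,\nu)$ returns box number $j$ with enclosing cell $\cell(q,a)$, if there is one. If $\nu$ is the name of $b$ and $q\in E(b)$, it returns $b$. This applies in particular when $q\in b$. If $q\notin E(b)$, it returns nothing or some other box.

\myparagraph{Data Structure.}
Let $f=\lceil3\log K\rceil$, and choose a uniformly random $f\times dL$ matrix over $GF(2)$. The \emph{fingerprint} of a cell is the product of this matrix with the lowest corner of the cell, written as a bit vector. Two different cells of the same shape have equal fingerprints with probability $2^{-f}$.

The \emph{record} of a light cell $c$ has three parts:
\begin{enumerate}
\item[(a)] the shape and the fingerprint of $c$;
\item[(b)] an \emph{entry} for each $b\in P(c)$, consisting of the name of $b$ and the fingerprint of $E(b)$;
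\item[(c)] for each axis, the compacted binary trie of the endpoints of these boxes, without edge labels. We keep its ordered tree structure, the depth of each branching vertex, and, for each leaf, the entry and the endpoint (lower or upper) that it represents.
\end{enumerate}
We pad all records to a common length of $O(K\log L)=O(L^{\eps})$ bits. By~(\ref{eq:reg}) and~(\ref{eq:choice}), they occupy $O(nm^dK\log L)=O(nL^{\eps})$ bits in total.

The records are packed into an array addressed by a minimal perfect hash function on the light cells. For $N$ keys of $O(L)$ bits, such a function needs $O(N+\log L)$ bits and can be evaluated in constant time~\cite{HT01}. We construct it independently of the random matrix, and we let it return some valid position on every argument. Thus any cell $c$ leads to the record of some light cell $c'$, and $c'=c$ whenever $c$ is light.

\myparagraph{Look-Up Tables.}
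A function whose argument and value have $O(L^{\eps})$ bits can be tabulated in $n^{o(1)}$ words. Given a record and $q$, we also need the fingerprints of $\cell(q,a)$ for all shapes $a$ in the record, and the bits of $q$ tested at all branching vertices of its tries. For a fixed record these $O(L^{\eps})$ bits are a linear function of $q$ over $GF(2)$. We cut $q$ into $O(1)$ chunks of at most $\frac12\log n$ bits and tabulate the contribution of each chunk for every possible record. The function is then evaluated by $O(1)$ look-ups and exclusive-or operations. These tables have size $n^{1/2+o(1)}$.

Tables of this size also let us compute $\lcp$ and test membership in $Z(a)$ in constant time. Hence we can test in constant time whether a box with known coordinates is registered at a given cell. The whole structure occupies $O(n)$ words and is built in $n\log^{O(1)}n$ expected time.

\myparagraph{Scanning a Cell.}
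Let $c\ni q$ be a cell that is not heavy. We read the record to which $c$ leads; let $c'$ be its cell. If $c'\ne c$, then $P(c)$ is empty and nothing has to be reported.

The \emph{slow method} calls $\fetch(q,\nu)$ for each name $\nu$ in the record and reports the returned boxes that contain $q$. It is always correct and takes $O(K)$ time. We use it only when the following procedure asks for it.
\begin{enumerate}
\item If the shape or the fingerprint of $c$ differs from part (a) of the record, stop.
\item Say that the entry of a box $b$ \emph{passes} if its fingerprint equals that of $\cell(q,a(b))$. If no entry passes, stop. If two entries have the same name and the same fingerprint, switch to the slow method.
\item For each axis $i$, restrict the trie to the set $V_i$ of endpoints of passing entries. Descend from the root, following the bit of $q_i$ at each branching vertex. This leads to an endpoint $v_i$ of some box $b$ with a passing entry. Call $\fetch$ with $q$ and the name of $b$. If it returns nothing, or a box that is not registered at $c$, switch to the slow method.
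\item Using the fetched coordinates, find the passing entries whose boxes contain $q$, as explained below. Fetch and report these boxes.
\end{enumerate}

If we stop in step 1, then $c'\neq c$. Stopping in step 2 is also correct, because the entry of a box that contains $q$ always passes.

Suppose that step 3 fetches a box $b^*$ registered at $c$. We claim that $b^*=b$. The cell $c$ is light, so $c'=c$ and $b^*$ has an entry in the record. This entry has the same name as that of $b$. It also has the same fingerprint, since $E(b^*)=\cell(q,a(b))$ and the entry of $b$ passes. By the test in step 2 the two entries coincide, which proves the claim.

In step 4 we therefore know the true value of each $v_i$. The descent guarantees that $v_i$ maximizes $\lcp(q_i,v)$ over $v\in V_i$. Let $\lambda=\lcp(q_i,v_i)$. We have $\lambda<L$, because query coordinates are odd and endpoints are even. Consider any other $v\in V_i$. The record gives $\lcp(v,v_i)$ and the order of $v$ and $v_i$. If $\lcp(v,v_i)>\lambda$, then $q_i$ compares with $v$ as it does with $v_i$. If $\lcp(v,v_i)<\lambda$, then $q_i$ compares with $v$ as $v_i$ does. Equality is impossible, since it would give $\lcp(q_i,v)>\lambda$. Thus $\lambda$ and one comparison of $q_i$ with $v_i$ determine which passing boxes contain $q$ on axis $i$. Intersecting these sets over all axes leaves exactly the boxes of $P(c)$ that contain $q$, and there are at most $\Delta$ of them.

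Every computation on the record in steps 1--4 is one of the tabulated functions described above. So a scan takes constant time unless it switches to the slow method.

\myparagraph{Analysis of Expected Time.}
Fix $q$, $c$, and the perfect hash function; this fixes $c'$. The slow method is used only if one of the following events occurs:
\begin{itemize}
\item $c'\ne c$, and these cells have the same shape and the same fingerprint;
\item the entry of some box $b$ with $q\notin E(b)$ passes;
\item two entries with the same name have the same fingerprint.
\end{itemize}
Indeed, if none of them occurs and we get past step 1, then $c'=c$ and each fetch in step 3 returns the box of its entry, which is registered at $c$.

Distinct boxes with the same name have distinct enclosing cells of the same shape. Each of the three events therefore requires a fingerprint collision between different cells of the same shape, and at most $1+K+K^2$ fixed pairs of cells are involved. The probability of using the slow method is $O(K^22^{-f})=O(1/K)$. Hence a scan takes $O(1)$ expected time, which completes the proof of Lemma~\ref{lemma:small}. \hfill$\Box$

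\end{document}
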